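\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
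\newcommand{\eps}{\varepsilon}
\newcommand{\sy}[1]{\langle #1\rangle}
\newcommand{\Lt}{\otimes^{\mathbb{L}}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Milnor $K$-theory and the homology of $\GL_n$\\ over local rings with finite residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a commutative local ring $A$ with infinite residue field, Nesterenko--Suslin and Guin proved that $H_d(\GL_nA,\GL_{n-1}A;\Z)$ is zero for $d<n$ and is the Milnor $K$-group $K_n^M(A)$ for $d=n$. We prove the same statement, for all $n$, when the residue field is finite with at least five elements. The bound five is optimal. The proof combines a comparison of affine and linear groups, a generating set for the top homology of the complex of partial bases, and a construction of Milnor symbols for partial bases.
\end{abstract}

\section{Introduction}

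\subsection{The first unstable homology group of $\GL_n$}

Let $A$ be a commutative local ring with maximal ideal $\m$ and residue field $k$, and set $G_n=\GL_nA$. Homology has integer coefficients unless others are shown. The groups $H_d(G_n,G_{n-1})$ measure the failure of homological stability, and the first of them that can be nonzero is described by the following ring.

\begin{definition}[\textbf{Milnor $K$-theory}]
The graded ring $K_*^M(A)$ is the tensor algebra of $A^\times$ modulo the relations $\{a,1-a\}=0$ for $a,1-a\in A^\times$ and $\{a,-a\}=0$ for $a\in A^\times$.
\end{definition}

If $|k|\geq5$, the second family of relations follows from the first. For $|k|>5$ see \cite[\S2.1]{LM}. In odd characteristic one of $1\pm a$ is a unit, and the usual argument for fields applies.

Suppose that $k$ is infinite. Extending a theorem of Suslin \cite{Su} on fields, Nesterenko--Suslin \cite{NS} and Guin \cite{Gu} proved that
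\begin{equation}\label{eq:NS}
H_d(G_n,G_{n-1})=0\ \text{ for } d<n,\qquad H_n(G_n,G_{n-1})\cong K_n^M(A).
\end{equation}

\subsection{Finite residue fields}

The hypothesis on $k$ excludes $\Z_p$, $\Z_{(p)}$, $\Z/p^j$, $\F_q[[t]]$, and the local ring at any closed point of a scheme of finite type over $\Z$. It is used twice in the classical proof: to show that affine groups have the homology of linear groups, and to put vectors in general position. Both steps need more elements of $k$ as the degree grows.

For finite $k$ there are partial results on the first half of \eqref{eq:NS}. Van der Kallen \cite{vdK} proved vanishing for $d$ up to about $n/2$. Mirzaii \cite[Theorem 3.2]{Mi} adapted the classical argument in degrees bounded in terms of $|k|$. Bernard--Miller--Sroka \cite{BMS} proved vanishing for all $d<n$ with coefficients in $\Z[1/2]$. More is known when $A$ is itself a finite field \cite{SW,GKRW2}. As far as we know, it has remained open whether there is any finite field $k$ such that \eqref{eq:NS} holds for all $n$ and all local rings with residue field $k$. Our main theorem determines all such fields.

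\begin{maintheorem}[\textbf{Obstruction Theorem}]\label{thm:A}
Let $A$ be a commutative local ring whose residue field is finite with at least $5$ elements, and let $n\geq1$. Then $H_d(G_n,G_{n-1})=0$ for $d<n$, and the cross product of classes in $H_1(G_1)=A^\times$ induces an isomorphism
\[K_n^M(A)\xrightarrow{\ \cong\ }H_n(G_n,G_{n-1}).\]
Consequently $H_n(G_n)\cong H_n(G_\infty)$, and there is an exact sequence
\[H_n(G_{n-1})\to H_n(G_n)\to K_n^M(A)\to0.\]
\end{maintheorem}

\begin{remark}
The conclusion fails for each of $A=\F_2,\F_3,\F_4$, whose Milnor $K$-groups vanish in degrees $\geq2$. For $\F_2$ we have $H_1(G_2,G_1)=\Z/2$. For $\F_4$ the group $G_2\cong A_5\times\Z/3$ has $H_2=\Z/2$, so $H_2(G_2,G_1)\neq0$. For $\F_3$ we have $H_3(G_3;\F_3)\neq0$ by \cite{Sp}, while $H_3(G_4;\F_3)=H_3(G_\infty;\F_3)=0$ by Theorem~\ref{thm:B} below and \cite{Q1}. Hence $H_4(G_4,G_3)\otimes\F_3=H_4(G_4,G_3;\F_3)\neq0$.
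\end{remark}

\begin{example}
Let $p\geq5$ be prime. For $A=\Z/p^j$ and $n\geq2$ we have $K_n^M(A)=0$, so $H_d(G_n,G_{n-1})=0$ for all $d\leq n$. For $A=\Z_{(p)}$ the real embedding detects $\{-1,\dots,-1\}$, so $H_n(G_n,G_{n-1})\neq0$ for every $n$.
\end{example}

\subsection{Affine groups}

From now on $k$ has $q=p^f$ elements, and we put $e=(p-1)f$. Thus $e\geq2$ exactly when $q\geq3$, and $e\geq3$ exactly when $q\geq5$. Let
\[\Aff_{r,m}=\Hom(A^m,A^r)\rtimes G_m\]
be the subgroup of $G_{r+m}$ fixing the first $r$ basis vectors. Unlike the case of infinite $k$, its homology can differ from that of $G_m$. The action of the scalars shows that the two agree in degrees less than $e$. We improve this to a range that grows with $m$.

\begin{maintheorem}[\textbf{Affine Theorem}]\label{thm:B}
Assume that $q\geq3$. Then $H_d(\Aff_{r,m},G_m)=0$ for all $r$ and all $d\leq m+e-2$. Moreover $H_d(G_n,G_{n-1})=0$ for $d<n$.
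\end{maintheorem}

The idea is to apply the scalar argument to a bar construction, whose rank $m$ part only begins in degree $m$. A Hopf algebra argument then carries the conclusion back to the groups. The use of this bar construction in homological stability is due to Galatius--Kupers--Randal-Williams \cite{GKRW1,GKRW2}, and the role of its Hopf structure was developed by Randal-Williams \cite{RW}.

\subsection{Symbols of partial bases}

A \emph{partial basis} of a free $A$-module is a sequence that extends to a basis. Equivalently, it is linearly independent modulo $\m$. A linear form $L$ assigns to a partial basis the symbol $\{L(v_1),\dots,L(v_r)\}$, provided that all $L(v_i)$ are units. For finite $k$ there are finite sets of vectors on which no $L$ has this property. The next theorem replaces general position.

\begin{maintheorem}[\textbf{Specialization Theorem}]\label{thm:C}
Assume that $q\geq4$, and let $M$ be a free $A$-module of finite rank. There is an alternating function assigning to each partial basis $(v_1,\dots,v_r)$ of $M$ an element $s(v_1,\dots,v_r)\in K_r^M(A)$, such that $s(\emptyset)=1$ and
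\[s(av,\sigma)=s(v,\sigma)+\{a\}s(\sigma),\qquad s(u,v,\sigma)=s(u,u+v,\sigma)+s(u+v,-v,\sigma)\]
for all $a\in A^\times$ and all partial bases $(v,\sigma)$ and $(u,v,\sigma)$.
\end{maintheorem}

\para{Outline of paper}
In \S\ref{sec:cycles} we find generators for the top cycles of the complex of partial bases. Theorem~\ref{thm:B} is proved in \S\ref{sec:affine}. These results are combined in \S\ref{sec:generate} to show that symbols generate $H_n(G_n,G_{n-1})$. We prove Theorem~\ref{thm:C} in \S\ref{sec:special} and use it in \S\ref{sec:final} to finish the proof of Theorem~\ref{thm:A}.

\para{Conventions}
We assume throughout that $q\geq3$, so every element of $A$ is a sum of two units. The letters $M,V,W,H$ denote free $A$-modules of finite rank. A \emph{line} is a summand of rank $1$. A \emph{triangle} is a triple of vectors, or of the lines they span, any two of which form a basis of the same rank $2$ summand.

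\section{Cycles in the complex of partial bases}\label{sec:cycles}

\subsection{Two connectivity theorems}

For a summand $V\subset M$, let $C_r(M|V)$ be the free abelian group on the sequences $(v_1,\dots,v_r)$ in $M$ that project to partial bases of $M/V$. We allow $r=0$. This is a chain complex under $\partial(v_1,\dots,v_r)=\sum_i(-1)^{i-1}(\dots,\widehat{v_i},\dots)$. Let $Z(M|V)$ be its group of cycles in the top degree $\rk M/V$. When $V=0$ we write $C(M)$ and $Z(M)$. Concatenation is written as a product; it satisfies the Leibniz rule.

\begin{theorem}[{\cite[Theorem 2.6]{vdK}}]\label{thm:vdk}
The complex $C(M|V)$ is exact below its top degree.
\end{theorem}

Let $\mathcal D_m$ be the complex whose basis in degree $j$ consists of the ordered decompositions $A^m=V_1\oplus\dots\oplus V_j$ into nonzero summands. Its differential is the alternating sum of the ways of merging adjacent summands. Up to a shift by $2$, it is the reduced chain complex of the split building. The sphericity of this building was proved by Charney \cite{Ch} for Dedekind domains, and in \cite[\S5 and Appendix]{BMS} for a class of rings containing all local rings.

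\begin{theorem}[\cite{BMS}]\label{thm:split}
The homology of $\mathcal D_m$ is concentrated in degree $m$.
\end{theorem}

\subsection{A presentation of the Steinberg module}

The \emph{elementary cycles} are the chains
\[(av)-(v)\quad(a\in A^\times),\qquad \partial(u,v,w)=(v,w)-(u,w)+(u,v)\quad(u,v,w\text{ a triangle}).\]
For $V$ of rank $r$, let $Q(V)$ be the quotient of $C_r(V)$ by all products $x\gamma y$ with $\gamma$ elementary. Since $\partial(u,v,w)+\partial(v,u,w)=(u,v)+(v,u)$, the generators of $Q(V)$ are alternating.

For a line $\ell\subset V$ define the \emph{residue} $\res_\ell\colon Q(V)\to Q(V/\ell)$ as follows. It sends $(v_1,\dots,v_r)$ to $(-1)^{r-i}(\bar v_1,\dots,\widehat{v_i},\dots,\bar v_r)$ if $v_i\in\ell$, and to $0$ if no $v_i$ lies in $\ell$. This respects the relations. Iterating residues along each complete flag gives a map
\[\alpha\colon Q(V)\to\Z[\text{complete flags of summands of }V].\]
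Up to a sign depending on $r$, it sends a basis to its apartment class, the signed sum of the $r!$ flags that it spans. The following is a version for local rings of Bykovski\u{\i}'s presentation \cite{By}.

\begin{proposition}\label{prop:presentation}
For every abelian group $E$, the map $\alpha$ is injective on $Q(V)\otimes E$.
\end{proposition}

\begin{proof}
We induct on $r$, the cases $r\leq1$ being clear. Fix a surjection $L\colon V\to A$. Call a vector \emph{good} if $L(v)$ is a unit, and \emph{bad} otherwise. Let $F_j\subset Q(V)\otimes E$ be generated by the bases with at most $j$ bad vectors. Every basis has a good vector, so $F_{r-1}$ is the whole group. We show by induction on $j$ that $\alpha$ is injective on $F_j$.

If $L(u)=L(v)=1$, the relation $(u,v)=(u,v-u)-(v,v-u)$ trades a good vector for one in $\ker L$. Hence $F_0$ lies in the image of the map
\[\bigoplus_{L(v)=1}Q(\ker L)\otimes E\to Q(V)\otimes E,\qquad (x_v)\mapsto\sum_v x_v\cdot(v).\]
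The residue at $Av$ recovers $x_v$. By the case of rank $r-1$, the map $\alpha$ is injective on this image.

Now let $1\leq j<r$. For each rank $j$ summand $W$ with $L(W)\subset\m$, choose a complement $H_W$. If $w$ is bad, $v$ is good and $a$ is a unit, then $(w,v)-(w,v+aw)=-(v,v+aw)$, and the right side has no bad vector. So modulo $F_{j-1}$, in a basis whose bad vectors span $W$ we may replace the good vectors by their projections to $H_W$. Any $x\in F_j$ is therefore congruent modulo $F_{j-1}$ to the sum of the images of elements $y_W\in Q(W)\otimes Q(H_W)\otimes E$ that involve only good vectors of $H_W$.

The part of $\alpha(x)$ supported on flags through $W$ is $\pm(\alpha\otimes\alpha)(y_W)$. If $\alpha(x)=0$, the inductive hypothesis for $W$ and for $H_W$ gives $y_W=0$. Thus $x\in F_{j-1}$, and so $x=0$.
\end{proof}

\subsection{Generators for the top cycles}

For $y\in Z(V)$ with $\rk V=r$, and $v$ unimodular modulo $V$, the chain
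\[[v,y]=(v)\,y-(-1)^r\,y\,(v)\]
is a cycle in $Z(V\oplus Av)$. A \emph{basic cycle} is an iterated bracket $\beta=[v_1,[\dots[v_j,\gamma]\dots]]$ with $\gamma$ elementary and $j\geq0$. We write $V_\beta$ for the span of its vectors.

\begin{proposition}\label{prop:cycles}
If $M\neq0$, then $Z(M)$ is generated by the products $\beta z$ with $\beta$ basic and $z\in Z(M|V_\beta)$.
\end{proposition}

As in \cite[\S3]{CFP}, we compare partial bases with the Steinberg module by recording their spans. Let $n=\rk M$. A \emph{basis module} is a chain complex $N$ with $N_r=\bigoplus N(V)$, the sum being over the rank $r$ summands of $M$, that has the following structure. The differential maps $N(V)$ into $\bigoplus_{H\subset V}N(H)$. For each $v$ unimodular modulo $V$ there is a homomorphism $y\mapsto yv$ from $N(V)$ to $N(V\oplus Av)$, and $\partial(yv)=(\partial y)v+(-1)^ry$. For example, $C(M)$ is a basis module when graded by spans.

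\begin{lemma}\label{lem:modules}
Every basis module is exact below degree $n$. Hence a surjection of basis modules is surjective on cycles of degree $n$.
\end{lemma}

\begin{proof}
Given $N$, form $\widetilde N=\bigoplus_VN(V)\otimes C(M|V)$ with the tensor product differential, graded by the total span. Multiplication is a surjection of basis modules $\widetilde N\to N$; call its kernel $N'$. Filtering by $\rk V$ and applying Theorem~\ref{thm:vdk} shows that $\widetilde N$ is exact below degree $n$. So $H_i(N)$ embeds in $H_{i-1}(N')$ for $i<n$. The first assertion follows by induction on $i$, for all basis modules at once. Applying it to the kernel of a surjection gives the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
Let $Y\subset C(M)$ be the basis module spanned by all products $x\gamma y$ with $\gamma$ elementary, so that $C(M)/Y=\bigoplus_VQ(V)$. On $Q(M)$ the map $\alpha$ factors through $\partial$, as one sees by sorting flags according to their hyperplane. Thus $\partial$ is injective on $Q(M)$ by Proposition~\ref{prop:presentation}, and $Z(M)\subset Y$.

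The identity $(v)\beta=[v,\beta]\pm\beta(v)$ shows that $Y$ is spanned by the products $\beta y$ with $\beta$ basic. Multiplication by the cycles $\beta$ is therefore a surjection of basis modules from a sum of shifts of the complexes $C(M|V_\beta)$ onto $Y$. Now apply Lemma~\ref{lem:modules}.
\end{proof}

\section{Affine Theorem}\label{sec:affine}

We prove Theorem~\ref{thm:B} by a joint induction on the following two statements.
\begin{itemize}
\item[$(\mathrm A_d)$] $H_d(\Aff_{r,m},G_m)=0$ for all $r$ and all $m\geq d-e+2$.
\item[$(\mathrm S_d)$] $H_d(G_n,G_{n-1})=0$ for all $n>d$.
\end{itemize}

\subsection{Step 1: The action of the scalars}

The next lemma follows the method of \cite[\S1]{NS}; see also \cite{Mi} and \cite[\S2]{Sc}. It uses the fact that a central element of a group acts trivially on its homology with any coefficients.

\begin{lemma}\label{lem:scalars}
Let $P=\Hom(A^m,A^r)$.
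\begin{enumerate}
\item[\textup{(a)}] Each $H_d(\Aff_{r,m},G_m)$ is a $p$-group of finite exponent.
\item[\textup{(b)}] If $X$ is an $\F_p[G_m]$-module on which the scalars act trivially, then $H_*(G_m;X\otimes H_j(P;\F_p))=0$ for $0<j<e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $j>0$ the group $H_j(P)$ is a $\Z_{(p)}$-module, because $P$ is one. Let $t=1+p$. Resolving $P$ by a simplicial free abelian group gives a filtration of $H_j(P)$ with $j$ quotients, such that multiplication by $t$ on $P$ induces multiplication by $t^i$ on the $i$th quotient. This automorphism of $P$ comes from a scalar matrix. So the nonzero integer $\prod_{i=1}^j(t^i-1)$ kills $H_*(G_m;H_j(P))$, and the Hochschild--Serre spectral sequence gives (a).

(b) Filter $H_*(P;\F_p)$ by the powers of the ideal generated by $H_1$. By Cartan's calculation \cite[Theorem V.6.6]{Br}, the quotients in degree $j$ are naturally the groups
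\[N=\textstyle\bigwedge^a(P/p)\otimes\Gamma^b(P[p]),\qquad a+2b=j.\]
Put $i=a+b$, so $1\leq i<e$, and let $T=(A/p)^{\otimes i}$. Viewed inside $(P/p)^{\otimes a}\otimes P[p]^{\otimes b}$, the group $N$ is a module over the ring $T^{\Sigma_i}$ of symmetric tensors, compatibly with $G_m$. For each unit $u$, the element $u^{\otimes i}-1$ kills $H_*(G_m;X\otimes N)$. It suffices to show that these elements generate the unit ideal of $T^{\Sigma_i}$.

Suppose not. Since $T$ is integral over $T^{\Sigma_i}$, there are homomorphisms $\phi_1,\dots,\phi_i$ from $A$ to a field of characteristic $p$ with $\prod_\nu\phi_\nu(u)=1$ for all units $u$.

If every $\phi_\nu$ kills $\m$, then some sum of $i$ powers of $p$ is divisible by $q-1$. Take the exponents modulo $f$, and carry until each power occurs at most $p-1$ times. This does not increase the number of terms. The resulting sum is positive and at most $q-1$, so it equals $q-1$ and has $e$ terms. This contradicts $i<e$.

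Otherwise choose $x\in\m$ such that the set $J$ of indices with $\tau_\nu=\phi_\nu(x)\neq0$ is nonempty. No $\tau_\nu$ is a root of unity, since $1-x^h$ is a unit for all $h\geq1$. Taking $u=1+x^h$ gives
\[\sum_{\emptyset\neq I\subset J}\tau_I^h=0\quad\text{for all }h\geq1,\qquad\text{where }\tau_I=\prod_{\nu\in I}\tau_\nu.\]
Choose a real-valued homomorphism $\lambda$ on the group generated by the $\tau_\nu$ with $\nu\in J$ that is nonzero on each of them and positive on at least one. Exactly one $I$ maximizes $\lambda(\tau_I)$, so that value of $\tau_I$ occurs only once in the sum. This contradicts the linear independence of distinct geometric sequences.
\end{proof}

\subsection{Step 2: From stability to affine groups}

Fix $r$. Block sum makes both $\coprod_mG_m$ and $\coprod_m\Aff_{r,m}$ into strict symmetric monoidal groupoids. We obtain differential graded algebras
\[R=\bigoplus_mC_*(G_m;\F_p)\ \subset\ R'=\bigoplus_mC_*(\Aff_{r,m};\F_p),\]
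with a second grading by the \emph{rank} $m$. Both equal $\F_p$ in rank $0$, and $R$ is a retract of $R'$. Set $\overline R=R'/R$. A class of rank $m$ and degree $d$ has \emph{excess} $d-m$.

\begin{lemma}\label{lem:cells}
The homology of $\F_p\Lt_R\overline R$ is concentrated in positive rank and in excess at least $e-1$.
\end{lemma}

\begin{proof}
Let $B=\Tor^R(\F_p,\F_p)$ and $B'=\Tor^{R'}(\F_p,\F_p)$. Because the groupoids are symmetric monoidal, these are connected graded-commutative Hopf algebras under shuffle and deconcatenation; see \cite[\S1]{RW}. The retraction makes $B$ a Hopf subalgebra of $B'$.

The stabilizer in $\Aff_{r,m}$ of a decomposition with ranks $m_1,\dots,m_j$ is $\prod_i\Aff_{r,m_i}$. By Shapiro's lemma, the rank $m$ part of the bar construction of $R'$ computes the hyperhomology of $\Aff_{r,m}$ with coefficients in $\mathcal D_m\otimes\F_p$. Put $X_m=H_m(\mathcal D_m;\F_p)$. Theorem~\ref{thm:split} gives
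\[B_{m,d}=H_{d-m}(G_m;X_m),\qquad B'_{m,d}=H_{d-m}(\Aff_{r,m};X_m).\]
Scalars and translations fix every decomposition. Lemma~\ref{lem:scalars}(b) and the Hochschild--Serre spectral sequence therefore show that $B'/B$ lies in excess at least $e$. The same is then true of the positive rank part of the quotient Hopf algebra $B''=\F_p\otimes_BB'$.

Consider the right $R'$-module $U=\F_p\Lt_RR'$. We have $U\Lt_{R'}\F_p\simeq\F_p\Lt_R\F_p$, and $U$ is recovered from this comodule by the cobar construction. Filtering by cobar length, which is bounded in each rank, gives a spectral sequence
\[\Cotor_{B'}(B,\F_p)\Longrightarrow H_*(U).\]
By Milnor--Moore \cite[\S4]{MM}, $B'$ is a cofree $B''$-comodule and $B=\F_p\,\square_{B''}B'$. Change of rings identifies the left side with $\Cotor_{B''}(\F_p,\F_p)$. A cobar word of length $j\geq1$ in $B''$ has excess at least $j(e-1)\geq e-1$. Since $U\simeq\F_p\oplus(\F_p\Lt_R\overline R)$, the lemma follows.
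\end{proof}

\begin{proposition}\label{prop:StoA}
If $(\mathrm S_{d'})$ holds for all $d'<d$, then $(\mathrm A_d)$ holds.
\end{proposition}

\begin{proof}
Let $\sigma\in C_0(G_1;\F_p)$ be the generator. The cone of left multiplication by $\sigma$ on $\overline R$ is $(R/\sigma R)\Lt_R\overline R$. Filtering $R/\sigma R$ by rank gives a spectral sequence converging to its homology and starting from
\[H_*(R/\sigma R)\otimes H_*(\F_p\Lt_R\overline R).\]
The first factor is $\F_p$ in rank $0$ and $H_*(G_n,G_{n-1};\F_p)$ in rank $n\geq1$.

Let $m\geq d-e+2$, and consider a nonzero homogeneous term $x\otimes y$ of rank $m+1$ and degree $d+1$. Its excess is at most $e-2$. By Lemma~\ref{lem:cells}, $y$ has excess at least $e-1$ and degree at least $e\geq2$. So $x$ has negative excess and degree less than $d$, contrary to the hypothesis. Hence the stabilization map
\[H_d(\Aff_{r,m},G_m;\F_p)\to H_d(\Aff_{r,m+1},G_{m+1};\F_p)\]
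is injective for all such $m$. Quillen \cite{Q2} proved, for any ring, that $G_\infty\to\Aff_{r,\infty}$ is an isomorphism on homology with field coefficients. So these groups have zero colimit, and they all vanish. Thus $H_d(\Aff_{r,m},G_m)$ is $p$-divisible, and it is zero by Lemma~\ref{lem:scalars}(a).
\end{proof}

\subsection{Step 3: From affine groups to stability}

Here we use the degeneration argument of \cite[\S2]{NS}, keeping track of the degrees in which it needs affine groups. Let $T_n=C_*(G_n;C(A^n))$ be the hyperchain complex. By Theorem~\ref{thm:vdk} it is exact below degree $n$, and $H_n(T_n)$ is the group of coinvariants
\[S_n=Z(A^n)_{G_n}.\]
Filter $T_n$ by the length $r$ of a partial basis. The $r$th quotient has homology $H_d(\Aff_{r,n-r})$ in degree $r+d$. The subcomplex $T_n'$ with $r\leq1$ has homology $H_*(G_n,\Aff_{1,n-1})$.

Let $c=\partial(e_1,e_2,e_1+e_2)\in Z(A^2)$. For $n\geq2$, left multiplication by $c$ defines filtered chain maps $\psi\colon T_{n-2}[2]\to T_n$ and $\bar\psi\colon T_{n-2}[2]\to T_n/T_n'$. There is a short exact sequence
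\begin{equation}\label{eq:cones}
0\to T_n'\to\cone(\psi)\to\cone(\bar\psi)\to0.
\end{equation}
On the $r$th quotient, with $r\geq2$ and $m=n-r$, the map $\bar\psi$ induces a homomorphism
\begin{equation}\label{eq:E1}
H_d(\Aff_{r-2,m})\to H_d(\Aff_{r,m}).
\end{equation}
The three terms of $c$ differ by elements of $G_2$, which commute with $G_m$, and their coefficients sum to $1$. So \eqref{eq:E1} is the identity on the common summand $H_d(G_m)$. In particular it is an isomorphism whenever $(\mathrm A_d)$ holds and $d\leq m+e-2$.

\begin{proposition}\label{prop:AtoS}
If $(\mathrm A_{d'})$ holds for all $d'\leq d$, then $(\mathrm S_d)$ holds.
\end{proposition}

\begin{proof}
Let $n>d$; we may assume that $n\geq2$. If $r\geq2$ and $r+d'\leq d+1$, then $d'<d$ and $d'\leq n-r$. So \eqref{eq:E1} is an isomorphism in degree $d'$, and $H_{d+1}(\cone\bar\psi)=0$. Also $H_d(\cone\psi)=0$, because $d<n$. Now \eqref{eq:cones} gives $H_d(G_n,\Aff_{1,n-1})=0$. Finally $H_d(\Aff_{1,n-1},G_{n-1})=0$ by $(\mathrm A_d)$.
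\end{proof}

\subsection{Assembling the proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Propositions~\ref{prop:StoA} and~\ref{prop:AtoS} give $(\mathrm A_d)$ and $(\mathrm S_d)$ for all $d$ by induction.
\end{proof}

Concatenation makes $S=\bigoplus_{n\geq0}S_n$ a graded ring. A cycle in $Z(M)$ has a well-defined class in $S_{\rk M}$, for which we use the same letter. Let $\sy a\in S_1$ be the class of $(av)-(v)$. These elements generate $S_1$, and $\sy{ab}=\sy a+\sy b$.

\begin{proposition}\label{prop:edge}
If $q\geq5$, there is an isomorphism $H_n(G_n,G_{n-1})\cong S_n/cS_{n-2}$. Up to a sign depending only on $n$, it takes the cross product of $a_1,\dots,a_n\in H_1(G_1)$ to $\sy{a_1}\cdots\sy{a_n}$.
\end{proposition}

\begin{proof}
For $n=1$, where $S_{-1}=0$, this is the usual identification of $H_1$ with the coinvariants of the augmentation ideal. Let $n\geq2$. Since $e\geq3$, the map \eqref{eq:E1} is an isomorphism for $d\leq m+1$. So $\cone(\bar\psi)$ is exact through degree $n+1$, and \eqref{eq:cones} gives
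\[H_n(G_n,\Aff_{1,n-1})\cong H_n(\cone\psi)=S_n/cS_{n-2}.\]
By Theorem~\ref{thm:B} the left side is $H_n(G_n,G_{n-1})$. On the image of $H_n(G_n)$, the isomorphism is induced by the inclusion of the length $0$ part of $T_n$. These inclusions respect products, so the last assertion follows from the case $n=1$.
\end{proof}

\section{Symbols generate}\label{sec:generate}

The main result of this section is the following.

\begin{proposition}\label{prop:generate}
Assume that $q\geq4$. There is a ring homomorphism $\eta\colon K_*^M(A)\to S$ with $\eta\{a\}=\sy a$, and $S_n=\eta(K_n^M(A))+cS_{n-2}$ for all $n$.
\end{proposition}

We first show that the cycles $\beta z$ of Proposition~\ref{prop:cycles} are products in $S$.

\begin{lemma}\label{lem:join}
Let $y\in Z(V)$, and let $z\in Z(M|V)$ have image $\bar z\in Z(M/V)$. The classes in $S$ of the cycles $yz$ and $zy$ are the products $y\cdot\bar z$ and $\bar z\cdot y$.
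\end{lemma}

\begin{proof}
Write $M=V\oplus H$ with ranks $r$ and $m$. The inclusion
\[C_*(G_m;C(H))\to C_*(\Aff_{r,m};C(M|V))\]
induces $H_d(\Aff_{j,m-j})\to H_d(\Aff_{r+j,m-j})$ on the $j$th filtration quotient. By Theorem~\ref{thm:B} this is an isomorphism for $j+d\leq m$. Using Theorem~\ref{thm:vdk}, we find that $Z(H)_{G_m}\to Z(M|V)_{\Aff_{r,m}}$ is surjective. Projection to $H$ is a left inverse, and hence an inverse. So $z$ agrees with its projection in the coinvariants of $\Aff_{r,m}$. This group fixes $y$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
\emph{The elements $\sy a$ are central.} For $y\in Z(H)$, the cycles $[av,y]$ and $[v,y]$ in $Z(Av\oplus H)$ differ by an automorphism. Subtracting them gives
\begin{equation}\label{eq:central}
\sy a\,y=(-1)^{\rk H}\,y\,\sy a.
\end{equation}

\emph{Relations in rank $2$.} Let $\tau(x,y)\in S_2$ be the class of $\partial(u,v,xu+yv)$ for units $x,y$. Thus $\tau(1,1)=c$. Rescaling the last vector or the first vector, and applying Lemma~\ref{lem:join} to the difference, gives
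\[\tau(bx,by)-\tau(x,y)=\sy{-x/y}\sy b,\qquad \tau(x,y)-\tau(x/a,y)=\sy a\sy y.\]
It follows that
\begin{equation}\label{eq:tau}
\tau(x,y)=c+\sy{-x/y}\sy y.
\end{equation}
If $x$ and $1-x$ are units, the equation $\partial\partial(e_1,e_2,e_1+e_2,xe_1+e_2)=0$ reads
\[\tau(1-x,x)-\tau(x-1,1)+\tau(x,1)-\tau(1,1)=0.\]
By \eqref{eq:tau} this says that $\sy{1-x^{-1}}\sy x=0$. Taking $x=(1-a)^{-1}$ gives $\sy a\sy{1-a}=0$. The function $a\mapsto\sy a\sy{-a}$ is additive by \eqref{eq:central}. It vanishes for $a\not\equiv1\bmod\m$, since then $-a=(1-a)/(1-a^{-1})$. Such units generate $A^\times$, so it vanishes identically. Thus $\eta$ exists.

\emph{Generation.} By \eqref{eq:central}, it remains to show that $S_1$ and $c$ generate the ring $S$. Call $\partial(u_0,\dots,u_n)\in Z(A^n)$ a \emph{simplex cycle} if any $n$ of the $u_i$ form a basis.

Every basic cycle $\beta=[v_1,[\dots[v_j,\gamma]\dots]]$ is an integral combination of simplex cycles in $V_\beta$. To see this, choose $o'\in V_\gamma$ with unit coordinates in each basis occurring in $\gamma$. This is possible because $\mathbb P^1(k)$ has more than three points. Then $o=o'+\sum v_i$ has unit coordinates in each basis occurring in $\beta$, and $\beta=\partial((o)\beta)$. Proposition~\ref{prop:cycles}, Lemma~\ref{lem:join} and \eqref{eq:tau} now give $S_2=S_1S_1+\Z c$.

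We claim that for $n\geq3$ every element of $S_n$ is \emph{decomposable}, meaning a sum of products of elements of positive degree. By Proposition~\ref{prop:cycles} and Lemma~\ref{lem:join}, only the basic cycles of rank $n$ need to be considered. They lie in the image of the map
\[D\colon S_{n-1}\to S_n,\qquad y\mapsto[v,y].\]
This map is a graded derivation, so it preserves decomposables. By induction it suffices to treat $n=3$, and there it suffices to treat simplex cycles.

Replace $u_i$ by $au_i$ in $\partial(u_0,u_1,u_2,u_3)$, and put $\gamma=(au_i)-(u_i)$. For $i=0$, $3$ and $1$ respectively, the cycle changes by
\[-\gamma\,\partial(u_1,u_2,u_3),\qquad \partial(u_0,u_1,u_2)\,\gamma,\qquad [u_0,\gamma]\big((u_3)-(u_2)\big)+\gamma\,\partial(u_0,u_2,u_3).\]
All three are decomposable by Lemma~\ref{lem:join}. The case $i=2$ follows, because scaling all four vectors by $a$ does not change the class. The group $G_3$ is transitive on quadruples of lines in general position, so all simplex cycles have the same class $\xi$ modulo decomposables. Since $q\geq4$, lifting five points of a smooth conic over $k$ gives $u_0,\dots,u_4\in A^3$ any three of which form a basis. The equation $\partial\partial(u_0,\dots,u_4)=0$ becomes $\xi-\xi+\xi-\xi+\xi=0$. Hence $\xi=0$.
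\end{proof}

\section{Specialization Theorem}\label{sec:special}

For the rest of the paper $q\geq4$. Write $K=K_*^M(A)$ and $\eps=\{-1\}$. The ring $K$ is graded-commutative, and $2\eps=0$.

\subsection{The module of symbols}

Let $\Lambda'(M)$ be the graded left $K$-module with a generator $[\sigma]$ of degree $r$ for each partial basis $\sigma$ of length $r$. The generators are alternating and satisfy $[av,\sigma]=[v,\sigma]+\{a\}[\sigma]$. (The brackets of cycles from \S\ref{sec:cycles} will not appear again.)

A \emph{frame} is the set of lines spanned by a partial basis. Choosing a generator for each line identifies $\Lambda'(M)$ with the span of the frames in the graded tensor product $K\otimes\bigwedge\Z[\text{lines}]$. So $\Lambda'(M)$ is free, with one generator for each frame. We calculate in this algebra, where $[v_1,\dots,v_r]=[v_1]\cdots[v_r]$ and $[av]=[v]+\{a\}$.

For a partial basis $(u,v)$ put
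\[\rho(u,v)=[u][v]+([v]-[u]+\eps)[u+v].\]
The relation $\{-a,a\}=0$ gives $\rho(au,av)=\rho(u,v)$. With $w=-u-v$ we have
\[\rho(u,v)=[u][v]+[v][w]+[w][u]+\eps([u]+[v]+[w])+\eps^2.\]
So $\rho(u,v)$ is an alternating function $\rho(T)$ of the triangle of lines $T=(Au,Av,Aw)$. Let $\Lambda(M)$ be the quotient of $\Lambda'(M)$ by the \emph{relations} $\rho(u,v)[\sigma]$, where $(u,v,\sigma)$ is a partial basis. Theorem~\ref{thm:C} says precisely that there is a graded $K$-linear map $s\colon\Lambda(M)\to K$ with $s[\emptyset]=1$.

We use two kinds of $K$-linear maps. First, the formula of \S\ref{sec:cycles} defines residues $\res_\ell\colon\Lambda'(M)\to\Lambda'(M/\ell)$. They kill each $\rho(T)$. Indeed, by symmetry we need only check $\ell=A(u+v)$, where the residue is $[\bar v]-[\bar u]+\eps=0$. Hence residues descend to $\Lambda$. Second, a linear form $L$ defines an \emph{evaluation} $\ev_L[v_1,\dots,v_r]=\{L(v_1),\dots,L(v_r)\}$ on the span of those frames where all $L(v_i)$ are units. It kills $\rho(u,v)$ when $L(u)$, $L(v)$ and $L(u+v)$ are units: after scaling so that $L(u+v)=1$, this is the Steinberg relation.

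\begin{lemma}\label{lem:syzygies}
The following identities hold in $\Lambda'(M)$.
\begin{enumerate}
\item[\textup{(i)}] If any three of the lines $\ell_0,\dots,\ell_3$ form a triangle, then $\sum_i(-1)^i\rho(\ell_0,\dots,\widehat{\ell_i},\dots,\ell_3)=0$.
\item[\textup{(ii)}] If the triangles $T$ and $T'$ together span a summand of rank $4$, then $\rho(T)\rho(T')=\rho(T')\rho(T)$.
\item[\textup{(iii)}] If $x_1+x_2+x_3+x_4=0$ and $(x_1,x_2,x_3)$ is a partial basis, then
\[\sum_{i\in\Z/4}\rho(x_i,x_{i+1})\big([x_{i+3}]-[x_{i+2}]+\eps\big)=0.\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the terms of length $2$ cancel. Taking residues shows that the terms of length $1$ cancel too. Since $q\geq4$, some linear form takes unit values on generators of all four lines, and evaluating it shows that the constant term is zero. Identity (ii) holds because $\rho$ has degree $2$.

For (iii), use $[x_3+x_4]=[x_1+x_2]+\eps$. In the sum of the terms $i=1$ and $i=3$, the multiples of $[x_1+x_2]$ cancel, leaving
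\[[x_2,x_3,x_4]-[x_1,x_3,x_4]+[x_1,x_2,x_4]-[x_1,x_2,x_3]+\eps\sum_{i<j}[x_i,x_j]+\eps^2\sum_i[x_i]+\eps^3.\]
This changes sign under a cyclic shift of the $x_i$. So it cancels the sum of the terms $i=2$ and $i=4$.
\end{proof}

\subsection{Constructing the specialization}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $M=A^n$. The \emph{pivot} of a unimodular vector is the index of its first unit coordinate. By descending induction on $i$ we construct $s$ on partial bases whose vectors all have pivot at least $i$, starting from $s[\emptyset]=1$. Suppose this is done for $i+1$. From now on all vectors have pivot at least $i$. Let $L$ be the $i$th coordinate. Call a vector, or its line, \emph{good} if its pivot is $i$ and \emph{bad} otherwise.

For a summand $W$ spanned by bad vectors, let $H_W$ be spanned by those standard basis vectors $e_j$ for which $j$ is not the pivot of a vector of $W$. Then $M=W\oplus H_W$, and $W'\subset W$ implies $H_W\subset H_{W'}$. Call a frame \emph{split} if its good lines lie in $H_W$, where $W$ is the span of its bad lines. Subframes of split frames are split. On the span of the split frames we define a $K$-linear map by
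\begin{equation}\label{eq:split}
s[w_1,\dots,w_h,v_1,\dots,v_j]=s[w_1,\dots,w_h]\cdot\{L(v_1),\dots,L(v_j)\},
\end{equation}
where the $w$'s are bad and the $v$'s are good.

A triangle is of one of three kinds: \emph{good} or \emph{bad} if all its lines are, and \emph{mixed} if it has exactly one bad line. The \emph{level} of a frame is its number of bad lines. The \emph{length} and \emph{level} of a relation $\rho(T)[\sigma]$ are the largest length and level of a frame occurring in it. We call the relation good, bad or mixed according to $T$.

We extend $s$ by induction on the length $r$, and for fixed $r$ by induction on the level $h$. Suppose that $s$ is defined on all earlier frames and kills all earlier relations. Give it arbitrary values in $K_r^M(A)$ on the generators for the nonsplit frames of length $r$ and level $h$. For a relation of length $r$ and level at most $h$, put
\[\delta(T;\sigma)=s(\rho(T)[\sigma]).\]
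Because shorter relations hold, $\delta$ depends only on the lines of $T$ and $\sigma$ and their order. It vanishes below level $h$. Multiplying an identity of Lemma~\ref{lem:syzygies} by further vectors and applying $s$ gives a linear equation among values of $\delta$, with coefficients $\pm1$. Below we leave these further vectors out of the notation.

\begin{claim}
The values of $s$ on the nonsplit frames of length $r$ and level $h$ can be chosen so that $\delta$ vanishes on all mixed relations.
\end{claim}

A mixed relation of level $h$ contains exactly two frames of length $r$ and level $h$. They differ by a \emph{move} $v\mapsto v+aw$, where $v$ and $w$ are a good and a bad vector of the frame and $a$ is a unit. The relation prescribes the difference of the values of $s$ on these two frames. Form the graph whose vertices are the frames of length $r$ and level $h$ and whose edges are the moves.

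Each component contains exactly one split frame. Its vertices are indexed by matrices in $A^{h\times(r-h)}$, and it is a Cartesian power of the graph on $A$ in which two elements are adjacent when their difference is a unit. The latter graph is complete multipartite with $q$ parts. It is connected, and its cycles are generated by $3$-cycles. So the cycles of a component are generated by $3$-cycles and by squares formed from two commuting moves.

It suffices to show that the oriented sum of $\delta$ around each such cycle is zero, for then we can correct $s$ starting from the split frame. In each case we give an identity whose relations of length $r$ and level $h$ are exactly the edges of the cycle, all its other relations being earlier. The signs necessarily agree with an orientation of the cycle, since the frames at its vertices cancel in the identity.
\begin{itemize}
\item For a $3$-cycle $v,\ v+aw,\ v+a'w$, use (i) for these three lines and $Aw$.
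\item For a square $v\mapsto v+w$, $v'\mapsto v'+w'$ with $v,v',w,w'$ independent, use (ii) for the two mixed triangles.
\item For a square that moves $v$ by independent bad vectors $w$ and $w'$, use (iii) with
\[(x_1,x_2,x_3,x_4)=(w,\ -v-w,\ -w',\ v+w').\]
\item For a square $v\mapsto v+aw$, $v'\mapsto v'+a'w$, rescale $v$ and $v'$ so that $a=a'=1$. If $v-v'$ is good, use (iii) with
\[(x_1,x_2,x_3,x_4)=(v,\ -v-w,\ v'+w,\ -v').\]
The two triangles containing $v-v'$ are good, and their relations have level $h-1$. If $v-v'$ is bad, write $1=b+b'$ with $b,b'$ units. The square is the sum of two $3$-cycles and two squares that move $v'$ by $bw$ and by $b'w$. Neither $b$ nor $b'$ is $1$ modulo $\m$, so both squares are of the kind just treated.
\end{itemize}
This proves the claim. Fix such a choice of values.

\begin{claim}
With this choice, $\delta$ also vanishes on all good and bad relations of level $h$.
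\end{claim}

Let $W$ be the span of the bad lines of such a relation $\rho(T)[\sigma]$. If all its good lines lie in $H_W$, then $\delta=0$ by \eqref{eq:split}. For bad $T$ this uses the case of pivots at least $i+1$, and for good $T$ it uses $\ev_L\rho(T)=0$.

Each of the following operations preserves $\delta$ up to sign, because all other relations in the identity quoted are mixed or earlier.
\begin{itemize}
\item Replace a good vector $v$ of $\sigma$ by $v+w$, where $w$ spans a bad line of $\sigma$. Use (ii) for $T$ and the triangle $(w,v,v+w)$.
\item For bad $T=(w,w',w+w')$, replace a good vector $v$ of $\sigma$ by $v+w$. Use (iii) with $(w+w',\ -w',\ v,\ -v-w)$.
\item For good $T=(v,v',v+v')$, replace $T$ by $(v+w,v',v+v'+w)$, where $w$ spans a bad line of $\sigma$. Use (iii) with $(v,\ v',\ -v-v'-w,\ w)$.
\end{itemize}
Here $w$ may be any generator of its line, and the lines of $T$ may be taken in any order. Since $A$ is additively generated by units, these operations carry all good lines into $H_W$. This proves the claim and completes the induction.
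\end{proof}

\section{Obstruction Theorem}\label{sec:final}

By Theorem~\ref{thm:C} the map $K\to\Lambda(M)$ given by $\kappa\mapsto\kappa[\emptyset]$ is injective, and we regard it as an inclusion. Residues detect its image, as they do for the Milnor $K$-theory of a rational function field.

\begin{lemma}\label{lem:constant}
If $x\in\Lambda(M)$ satisfies $\res_\ell x=0$ for every line $\ell$, then $x\in K$.
\end{lemma}

\begin{proof}
Let $\Lambda_{\leq r}$ be the $K$-span of the generators of length at most $r$. The defining relations of $Q$ hold in $\Lambda(M)$ up to shorter terms, so there is a surjection
\[\bigoplus_{\rk V=r}K\otimes Q(V)\to\Lambda_{\leq r}/\Lambda_{\leq r-1}.\]
Suppose that $x\in\Lambda_{\leq r}$ with $r\geq1$, and let $(y_V)$ be a preimage of its class. The iterated residue along a complete flag of $V$ kills $\Lambda_{\leq r-1}$. It sends $x$ to the coefficient of that flag in $\alpha(y_V)$, viewed in $K\subset\Lambda(M/V)$. Hence $\alpha(y_V)=0$, and $y_V=0$ by Proposition~\ref{prop:presentation}. So $x\in\Lambda_{\leq r-1}$, and we finish by induction.
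\end{proof}

\begin{proposition}\label{prop:theta}
There is a homomorphism of graded rings $\theta\colon S\to K$ with $\theta\sy a=-\{a\}$ and $\theta(c)=0$.
\end{proposition}

\begin{proof}
Let $\rk M=n$. Sending each basis to the symbol of its dual basis defines a homomorphism $z\mapsto z^*$ from $C_n(M)$ to $\Lambda(M^*)$. Let $\ell\subset M^*$ be a line with annihilator $H\subset M$, so that $M^*/\ell=H^*$. The $i$th vector dual to a basis lies in $\ell$ exactly when the $i$th face of that basis spans $H$. In that case the other dual vectors restrict to the dual basis of the face. Therefore
\[\res_\ell(z^*)=(-1)^{n-1}\big((\partial z)_H\big)^*,\]
where $(\partial z)_H$ is the part of $\partial z$ consisting of bases of $H$.

If $z$ is a cycle, Lemma~\ref{lem:constant} shows that $z^*\in K_n^M(A)$. Put $\theta(z)=z^*$. The group $\GL(M)$ fixes $K\subset\Lambda(M^*)$ pointwise, so $\theta$ factors through $S_n$. It is multiplicative because dual bases are compatible with direct sums.

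In rank $1$ we get $\theta\sy a=[a^{-1}x]-[x]=-\{a\}$. If $(x,y)$ is dual to $(e_1,e_2)$, then
\[\theta(c)=[y-x,x]-[x-y,y]+[x,y]=\rho(y-x,x)=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The vanishing for $d<n$ is part of Theorem~\ref{thm:B}. By Proposition~\ref{prop:generate}, the map $\eta$ induces a surjection $K_n^M(A)\to S_n/cS_{n-2}$. By Proposition~\ref{prop:theta}, the map $(-1)^n\theta$ induces a left inverse, so this surjection is an isomorphism. Proposition~\ref{prop:edge} identifies it, up to sign, with the cross product map to $H_n(G_n,G_{n-1})$.

Cross products come from $H_n(G_n)$, so $H_n(G_n)\to H_n(G_n,G_{n-1})$ is surjective. This gives the exact sequence. The same surjectivity for $n+1$ shows that $H_n(G_n)\to H_n(G_{n+1})$ is injective. Together with the vanishing statement, this gives $H_n(G_n)\cong H_n(G_\infty)$.
\end{proof}

\end{document}
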